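# Locating the Mobility Edge with the Localization Landscape on the Bethe Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Localization Landscape Theory identifies the mobility edge with the percolation threshold of an effective potential $1/u$. On the Bethe lattice this proposal has been tested numerically and in a large-connectivity approximation. Here we treat it rigorously, for uniform disorder and every degree $K+1\ge3$. We prove that the band edge is localized if and only if the landscape is finite, which settles a recent conjecture on the onset of localization. Just above the onset we prove that a mobility edge exists and lies at $\langle u\rangle/\langle u^2\rangle$, up to a quadratic correction. We also prove that landscape percolation has the mean-field exponents $\gamma=\nu=1$. For $K=2$ and for all $K\ge100$, the percolation line leaves the band edge with a strictly smaller slope than the mobility edge.

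---

Disorder can trap a quantum particle through interference alone [1]. Localized and extended states are separated by a mobility edge, whose position is rarely known except numerically. The Localization Landscape Theory (LLT) [2] replaces the disorder by an effective potential $1/u$, obtained from one linear equation. Filoche *et al.* [3] proposed that the mobility edge is the energy at which the wells of $1/u$ percolate.

Tonetti, Cugliandolo and Tarzia [4] tested this proposal on the Bethe lattice, where the Anderson model obeys closed cavity equations [5]. Their numerical solution at $K=2$ gives two distinct critical lines, close to each other at weak disorder, and mean-field percolation exponents. In a sequel [6] they conjectured that localization sets in at the disorder $W_{\min}$ where the percolation line starts. They derived this in a large-$K$ approximation. There the mobility edge continues the isolated eigenvalue of Ref. [7], and enters the band faster than the percolation line by a factor of order $\ln K$. At $K=2$ their data do not resolve the onset.

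On the rigorous side, Aizenman and Warzel [8] showed that the band edge is extended for $W<(\sqrt K-1)^2$, which is at most $W_{\min}/2$. Drogin and Smart [9] treated the limit of weak disorder. Aggarwal and Lopatto [10] established mobility edges for unbounded potentials and sufficiently large $K$. To our knowledge, neither the onset of localization nor a mobility edge has been established for uniform disorder at small $K$. In this work we obtain both for every $K\ge2$, and compare them with the LLT.

We consider the *Anderson model* with unit hopping, and measure energies from the lower band edge:

$$H_+=2\kappa-A+V,\qquad \kappa=\sqrt K . \tag{1}$$

Here $A$ is the adjacency matrix and the $V_i$ are independent and uniform on $[0,W]$. The spectrum is $[0,4\kappa+W]$, and the upper edge follows by symmetry. We write $G(z)=(H_+-z)^{-1}$, $\Delta=(\kappa-1)^2$, and $\langle\cdot\rangle$ for the disorder average. The notation $a\asymp b$ means that $a/b$ lies between two positive constants.

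The *Localization Landscape* is $u_i=\sum_jG_{ij}(0)$, defined as the increasing limit of its finite-volume versions. A *branch* is a rooted tree in which each site has $K$ children. Let $\Gamma(z)$ be its Green's function at the root, $g=\Gamma(0)$, and $y$ its landscape at the root. The cavity equations read

$$\Gamma^{-1}=2\kappa+V-z-\sum_{k=1}^K\Gamma_k,\qquad y=g\Big(1+\sum_{k=1}^Ky_k\Big). \tag{2}$$

With $Y=1+\sum_{k=1}^{K+1}y_k$ and $\mu=2\kappa-\sum_{k=1}^{K+1}g_k$, they imply

$$\frac1{2\kappa+V}\le g\le\frac1{\kappa+V},\qquad u_0=\frac{Y}{\mu+V_0},\qquad \mu_0:=\kappa-\frac1\kappa\le\mu\le2\kappa . \tag{3}$$

*Anderson localization.* Our first result shows that the landscape decides whether a localized band tail exists, and determines how wide it is.

**Theorem 1.** *For every $K\ge2$ there is a finite $W_{\min}\ge2\Delta$ such that, almost surely:*

*(a) For $0<W\le W_{\min}$, $u$ is infinite and the spectrum near $E=0$ is purely absolutely continuous.*

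*(b) For $W>W_{\min}$, $u$ has finite moments of all orders and the spectrum near $E=0$ is pure point.*

*(c) For small $W-W_{\min}>0$, the spectrum is pure point in $(0,E_{\rm loc}-\delta)$ and purely absolutely continuous in $(E_{\rm loc}+\delta,E_0)$. Here $E_0>0$ depends only on $K$, and*

$$E_{\rm loc}=E_*+O(E_*^2),\qquad E_*=\frac{\langle u\rangle}{\langle u^2\rangle}\asymp W-W_{\min},\qquad \delta=e^{-c/\sqrt{E_*}} . \tag{4}$$

The threshold $W_{\min}$ is the point where the linear part of the recursion for $y$ becomes unstable, so it is the one of Refs. [4,6]. Parts (a) and (b) therefore prove the conjecture of Ref. [6]. For $K=2$ we obtain $0.343<W_{\min}<0.361$.

Equation (4) has a simple meaning. Near the onset, the mean landscape of $H_+-z$ is dominated by a pole at a small positive energy. Its value and derivative at $z=0$ are $\langle u\rangle$ and $\langle u^2\rangle$, so their ratio locates the pole. The theorem identifies this pole with the mobility edge.

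*Localization Landscape percolation.* Call a site open at energy $E$ if $1/u_i\le E$. Let $C_{\rm perc}(r)$ be the probability that two sites at distance $r$ lie in the same open cluster. Let $S$ be the mean size of the cluster of an open site.

**Theorem 2.** *For every $K\ge2$ and $W>W_{\min}$ there is $E_{\rm perc}\in(0,\infty)$ such that infinite clusters exist for $E>E_{\rm perc}$ and do not exist for $E<E_{\rm perc}$. As $E\uparrow E_{\rm perc}$, uniformly in $r$,*

$$C_{\rm perc}(r)\asymp K^{-r}e^{-r/\xi},\qquad \xi\asymp S\asymp(E_{\rm perc}-E)^{-1}. \tag{5}$$

Thus $\gamma=\nu=1$, with all correlations of the landscape taken into account. The last result compares the two transitions in the regime where the numerical lines nearly merge.

**Theorem 3.** *For $K=2$ and for every $K\ge100$,*

$$\limsup_{W\downarrow W_{\min}}\frac{E_{\rm perc}}{E_{\rm loc}}<1 . \tag{6}$$

*For $K\ge100$ the left side is also at most $5.3/\ln K$.*

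The factor $\ln K$ confirms, as an upper bound, the large-$K$ prediction of Ref. [6].

*Conclusion.* The two transitions start at the same point for every $K$. The width of the localized tail is then set by two moments of $u$. For the degrees covered by Theorem 3, percolation misses a finite fraction of that tail, however close $W$ is to the onset. We have not proved Eq. (6) for $3\le K\le99$. Our results also leave open the position of the mobility edge far from $W_{\min}$, and the jump of the inverse participation ratio reported in Ref. [4].

## End Matter: Transfer Operator for the Landscape

Here and in Sec. I below, the constants $c,C>0$ depend only on $K$ and on a compact range of $W>0$.

*Truncated branches.* Let $G^R$ be the Green's function of the first $R$ generations of a branch, and $g_R=G^R_{00}$. For complex $|z|\le1/(6R^2)$, the cavity function in the $k$-th generation from the bottom has modulus at most $1/(\kappa+V-2k|z|)$. This follows from Eq. (2) by induction. Indeed, $K/(\kappa-d)=\kappa+d+d^2/(\kappa-d)$, and the last term is at most $|z|$ for $d\le2R|z|$. Multiplying along a path gives

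$$|G^R_{0j}(z)|\le\tfrac32\Pi_j,\qquad \Pi_j=\prod_{i\in[0,j]}(\kappa+V_i)^{-1}. \tag{7}$$

Let $\Sigma_r$ be the sum of $\Pi_j^2$ over generation $r$. We have $\Sigma_r\le1$ and $\langle\Sigma_r\rangle\le[\kappa/(\kappa+W)]^r$, so every $L^p$ norm of $\Sigma_r$, $p<\infty$, decays exponentially.

The resolvent identity gives $|g_{r+1}-g_r|\le C\Sigma_r$ for $|z|\le1/(6(r+1)^2)$. On the disc of half that radius, Cauchy's estimate bounds the $k$-th derivative of this difference by $C_kr^{2k}\Sigma_r$. Summing over $r$ yields, in $L^2$,

$$g_R(E)=g+Eg'+O(E^2+e^{-cR}),\qquad 0\le E\le1/(12R^2), \tag{8}$$

where $g'=\Gamma'(0^-)$. For $z\le0$, the expansion in walks shows that all derivatives of $g_R$ are positive and increase with $z$ and $R$. Hence the first two derivatives of $\Gamma$ have bounded moments up to $z=0$.

*Transfer operator.* Consider a path of $n$ sites, each carrying $K-1$ side branches. Eliminating the branches leaves a tridiagonal matrix with off-diagonal entries $-1$ and independent diagonal entries

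$$a_j=2\kappa+V_j-z-\sum_{\rm side}\Gamma_k(z). \tag{9}$$

Call its determinant $D_n$, with $D_0=1$. The end-to-end Green's function is $1/D_n$.

For $z\le0$ we have $a_j\ge\kappa+1/\kappa>2$. Fix $a_0\in(2,\kappa+1/\kappa)$ and write $1/D_n$ as a complex Gaussian integral, in the spirit of Ref. [4]. Averaging gives, in $L^2(\mathbb C)$,

$$\langle1/D_n\rangle=(f,M(BM)^{n-1}f), \tag{10}$$

where $M$ acts by multiplication and

$$f=\frac{e^{-a_0|x|^2/2}}{\sqrt\pi},\qquad M=\langle e^{-(a-a_0)|x|^2}\rangle,\qquad B(x,x')=f(x)\,e^{2{\rm Re}\,\bar xx'}f(x').$$

The operator $KBM$ is Hilbert–Schmidt with a strictly positive kernel. By the Perron–Frobenius–Jentzsch theorem, its leading eigenvalue $\Lambda$ is simple and strictly dominant. This eigenvalue and its projector are analytic in $M\in L^\infty$ [11]. In particular $K^n\langle1/D_n\rangle\asymp\Lambda^n$.

Set $z=0$ and write $V=W\omega$. Since $|\partial_Wg|\le g'$, the multiplier $M$ is Lipschitz in $W$. It decreases pointwise with $W$, at a rate bounded below on $1\le|x|\le2$. First-order perturbation theory therefore gives $\Lambda(W)-\Lambda(W')\asymp W'-W$ for $W'>W$. Comparison with constant potentials gives $\Lambda\to\kappa$ as $W\to0$, and the bounds in Eq. (3) give

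$$\frac KW\ln\Big(1+\frac W{2\kappa}\Big)\le\Lambda\le\frac KW\ln\Big(1+\frac W\kappa\Big). \tag{11}$$

So $\Lambda=1$ has a unique solution, which we define to be $W_{\min}$.

For large $R$, define $a_j^R$, $D_n^R$ and $\Lambda_R(E)$ by using the real quantity $g_R(E)$ in Eq. (9). Equation (8) and analyticity in $M$ give

$$\Lambda_R(E)=\Lambda+E\Lambda'+O(E^2+e^{-cR}), \tag{12}$$

where $\Lambda'=\partial_z\Lambda(0^-)$. Both $\Lambda'$ and $\partial_E\Lambda_R$ are at least $c$. This is because the $a_j$ decrease with energy at least at unit rate, and $\partial_{a_j}\ln D_n\ge1/a_j$.

*Moments of the landscape.* On the full lattice, each end of a path carries one extra branch. This replaces $f$ by $\tilde f=f\langle e^{\Gamma|x|^2}\rangle$, which is still in $L^2$. For $z\le0$ and $\Lambda(z)<1$,

$$\sum_j\langle G_{0j}(z)\rangle=\frac{K+1}K\big(\tilde f,M(1-KBM)^{-1}\tilde f\big)-\frac1K(\tilde f,M\tilde f)=\frac{Z(z)}{1-\Lambda(z)}+Z_1(z).$$

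Near $(W,z)=(W_{\min},0)$, the functions $Z\ge c$ and $Z_1$ are bounded together with their $z$-derivatives.

At $z=0$ the left side is $\langle u\rangle$. Its derivative is $\sum_j\langle G_{0j}u_j\rangle$, which equals $\langle u^2\rangle$ after exchanging $0$ and $j$ by a lattice symmetry. Consequently

$$E_*=\frac{1-\Lambda}{\Lambda'}+O\big((1-\Lambda)^2\big)\asymp W-W_{\min}. \tag{13}$$

The same expansion shows that $\langle y\rangle<\infty$ exactly when $\Lambda<1$. For integers $p\ge2$, Eqs. (2) and (3) give

$$\langle y^p\rangle\le\langle(\kappa+V)^{-p}\rangle\big(K\langle y^p\rangle+\text{terms in lower moments}\big),\qquad K\langle(\kappa+V)^{-p}\rangle<1 .$$

This also holds at finite depth, since $y$ increases with depth. Hence all moments are finite for $W>W_{\min}$. The case $p=2$ reads

$$\langle y^2\rangle\le\frac{(1+K\langle y\rangle)^2}{\kappa W}. \tag{14}$$

For $W\le W_{\min}$, Eq. (14) at finite depth and the Paley–Zygmund inequality give $\Pr(y=\infty)>0$. Since $q=\Pr(y<\infty)$ satisfies $q=q^K$, the landscape is almost surely infinite.

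# Supplemental Material

Section I completes the proof of Theorem 1. Sections II and III prove Theorems 2 and 3.

## I. Anderson Localization near the Band Edge

We show that $\Lambda_R$ determines the spectral type.

**Proposition.** *Let $R$ be large and $0<E\le1/(12R^2)$.*

*(i) If $\Lambda_R(E)<1-e^{-cR}$, then $\lim_{\alpha\downarrow0}\sum_j|G_{0j}(E+i\alpha)|^2<\infty$ almost surely.*

*(ii) For almost every $E$ with $\Lambda_R(E)>1+e^{-cR}$, ${\rm Im}\,G_{00}(E+i0)>0$ almost surely.*

We use the criteria of Simon and Wolff [13], in the form quoted in Ref. [8]. If conclusion (i) holds at almost every energy of an interval, the spectrum there is pure point. If conclusion (ii) does, it is purely absolutely continuous. By the cavity equations, it suffices to prove the Proposition on a branch.

The fractional-moment method is due to Ref. [12]. The bound (S2), the comparison with truncated branches, and the mechanism of delocalization by resonances are due to Ref. [8]. We give full proofs because we need them at the sharp threshold and for bounded disorder.

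### A. Comparison with truncated branches

Let $z=E+i\alpha$ with $\alpha>0$ small, and set $F_n(s)=\langle|D_n|^{-s}\rangle$ for $0<s<1$. For $j$ at distance $n$ from the root, $G_{0j}=G_{jj}/D_n$. Every diagonal Green's function has the form $1/(V_j-\zeta)$, with $\zeta$ independent of $V_j$. Averaging over $V_j$ alone therefore gives

$$\langle|G_{jj}|^s\rangle_{V_j}\le\frac C{1-s},\qquad \Pr(|G_{jj}|>L)\le\frac CL . \tag{S1}$$

We first show that, uniformly in $\alpha$,

$$F_n(s)\le C_s\kappa^{-sn}. \tag{S2}$$

Splitting a path at one site gives $D_{n+m+1}=D_nD'_m(a-\gamma-\gamma')$, where $\gamma=D_{n-1}/D_n$ and $\gamma'$ are the end Green's functions of the two segments.

For large $L$, at least half of $\langle|V-\zeta|^{-s}\rangle_V$ comes from $|V-\zeta|\ge1/L$, uniformly in $\zeta$. Indeed, the remainder vanishes unless $\zeta$ is within $1/L$ of $[0,W]$. In that case the remainder is $O(L^{s-1})$, while the total is at least $(W+1)^{-s}$.

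Restricting to $|a|,|\gamma|,|\gamma'|\le L$ thus gives $F_{n+m+1}\ge c_sF_nF_m$, so $c_sF_{n-1}$ is supermultiplicative. At fixed $\alpha$, the bounds $\sum_j|G_{0j}|^2\le\alpha^{-2}$ and $|G_{jj}|\ge c\alpha$ give $\limsup F_n^{1/n}\le\kappa^{-s}$. Equation (S2) follows.

Next, $\Gamma-g_R=\sum_jG^R_{0j_-}G_{j0}$. The sum runs over the $K^R$ sites just outside the truncated branch, and $j_-$ is the parent of $j$. Choose $m$ so large that $q_m=\langle(1+V/\kappa)^{-m}\rangle<K^{-2}$, and set $s=m/(m+2)$. Apply Hölder's inequality, with the $m$-th moment of Eq. (7) and the moment of order $m/(m+1)$ of $G_{j0}$. This gives

$$\langle|\Gamma-g_R|^s\rangle\le CK^R\kappa^{-2sR}q_m^{sR/m}=C(K^2q_m)^{sR/m}.$$

Hence there is $\tau=e^{-c_1R}$ such that, for all sufficiently small $\alpha$,

$$\Pr\big(|\Gamma(E+i\alpha)-g_R(E)|>\tau\big)\le\tau . \tag{S3}$$

Call a path site *good* if none of its side branches has this deviation. A site is bad with probability at most $K\tau$, independently of its own potential.

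On a good stretch, $|a_j-a_j^R|\le K\tau$. Along the interpolation between the two matrices, the real part stays above $a_0-2>0$. Therefore

$$\big|\ln|D_n|-\ln D_n^R\big|\le Cn\tau . \tag{S4}$$

We prove the Proposition with $e^{-cR}=\tau^{1/4}$.

### B. The localized side

Take $s=1-\sqrt\tau$, and let $F_n^{\rm g}$ be the contribution of entirely good paths to $F_n(s)$. By Eq. (S4) and $D_n^R\le C^n$,

$$K^nF_n^{\rm g}\le C\big(\Lambda_Re^{C\sqrt\tau}\big)^n .$$

If $\Lambda_R<1-\tau^{1/4}$, then $\mathcal F:=\sum_nK^nF_n^{\rm g}\le C\tau^{-1/4}$.

Now split a path at its first bad site $j$, so that $1/D_n=G_{jj}/(D_{j-1}D'_{n-j})$. Average over $V_j$ using Eq. (S1). The two segments and the badness of $j$ are independent, so

$$F_n\le F_n^{\rm g}+C\sqrt\tau\sum_{j=1}^nF^{\rm g}_{j-1}F_{n-j}.$$

For large $R$ we have $CK\sqrt\tau\,\mathcal F<1/2$. Every partial sum of $\sum_nK^nF_n$ is then at most $2\mathcal F$. Thus $\langle(\sum_j|G_{0j}|^2)^{s/2}\rangle$ is bounded uniformly in $\alpha$, and monotone convergence proves (i).

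### C. The delocalized side

For almost every $E$, the limit $\Gamma=\Gamma(E+i0)$ exists and is finite almost surely. By Eq. (2), $q=\Pr({\rm Im}\,\Gamma=0)$ satisfies $q=q^K$. We assume that $\Gamma$ is almost surely real and derive a contradiction.

*Full support.* The support of $\Gamma$ in $\mathbb R\cup\{\infty\}$ is invariant under $\gamma\mapsto1/(2\kappa+v-E-K\gamma)$ for every $v\in[0,W]$. For $v<E$ this Möbius map is elliptic, and for some such $v$ it is conjugate to an irrational rotation. The support is therefore the whole projective line. Since $a_j$ also contains an independent uniform variable, its density is bounded below on $[-3,3]$.

*Resonances.* Define $T_j(p,q)=(q,a_jq-p)$, which sends $\gamma=p/q$ to $1/(a_j-\gamma)$. We claim that for some $n$ and every real unit vector $v$,

$$\Pr\big(\|T_1\cdots T_nv\|<\tfrac12\big)\ge3K^{-n}. \tag{S5}$$

Restricting the average in $M$ to good sites changes it by $O(\tau)$ in $L^\infty$. Together with Eq. (S4) and $\Lambda_R>1+\tau^{1/4}$, this gives

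$$K^m\langle1/D_m;\ \text{all good}\rangle\ge c\big[(\Lambda_R-C\tau)e^{-C\tau}\big]^m\to\infty . \tag{S6}$$

Take $n=m+2$ and fix a good stretch $1,\dots,m$. All its $a_j$ exceed $2$, so $D_m\ge m+1$ and $b_0=D_{m-1}/D_m\in(0,1)$. The product $T=T_1\cdots T_m$ has unit determinant and satisfies

$$T(1,b_0)=(1/D_m,0),\qquad \|T(0,1)\|\le\sqrt2D_m .$$

Write $v=(p,q)$. With probability at least $c$, we have $2\le|a_n|\le3$, with the sign for which $q'=a_nq-p$ obeys $1\le|q'|\le4$. Then

$$T_{m+1}T_nv=q'(1,b),\qquad b=a_{m+1}-q/q' .$$

With conditional probability at least $c/D_m$, we have $|b-b_0|\le1/(20D_m)$. The final norm is then at most $4(1/D_m+\sqrt2/20)$, which is below $1/2$ for $m\ge20$. Equation (S6) now proves (S5).

*Contradiction.* Restore $\alpha>0$, and define $I={\rm Im}\,\Gamma/(1+|\Gamma|^2)>0$ for every subtree. For a site $j$ at distance $n$, let $v_j$ be the unit vector along $(\Gamma_j,1)$. Since ${\rm Im}\,a_i\le0$, no $T_i$ decreases ${\rm Im}(p\bar q)$. Hence

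$$I_0\ge I_j/\|T_1\cdots T_nv_j\|^2 .$$

Set $p_0=K^{-2n}$ and choose $\iota>0$ with $\Pr(I>\iota)\le p_0\le\Pr(I\ge\iota)$. In each of the $K^n$ subtrees, choose an event $\mathcal B_j\subset\{I_j\ge\iota\}$ of probability exactly $p_0$. These events are independent.

Let $\mathcal R_j$ be the event in Eq. (S5) along the path to $j$, evaluated at $\alpha=0$ with $v=v_j$. The matrices on that path are independent of the subtree at $j$. By inclusion–exclusion,

$$\Pr\Big(\bigcup_j\mathcal R_j\cap\mathcal B_j\Big)\ge3p_0-K^{2n}p_0^2=2p_0 .$$

At fixed $n$, the norms converge almost surely as $\alpha\to0$. Thus $\Pr(I_0>\iota)\ge2p_0-o(1)$, which contradicts the choice of $\iota$. This proves (ii).

### D. The mobility edge

With $R=\lfloor(12E)^{-1/2}\rfloor$, Eq. (12) becomes $\Lambda_R(E)=\Lambda+\Lambda'E+O(E^2)$. The Proposition then gives the spectral statements in Theorem 1(a) and (b). Together with Eq. (13), it also gives absolutely continuous spectrum for $2E_*\le E<E_0$.

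For $E\le2E_*$, fix $R=\lfloor(24E_*)^{-1/2}\rfloor$. Then

$$\Lambda_R(E)-1=\Lambda'(E-E_*)+O(E_*^2),$$

and this function increases at a rate of at least $c$. Define $E_{\rm loc}$ as its zero. The Proposition applies outside a window of width $Ce^{-cR}$ around that zero, which proves (c). The bound $W_{\min}\ge2\Delta$ is derived in Sec. III.

## II. Critical Behavior of Landscape Percolation

Mean-field behavior is known for level sets of the Gaussian free field on trees [14]. That analysis uses the Markov property of the field, so we proceed differently.

Fix $W>W_{\min}$ and set $h=1/E$. Constants are uniform for $h$ in a compact subset of $(0,h_1]$, where $h_1$ is arbitrary but fixed. Let $P_n(h)$ be the probability that $u\ge h$ on $n$ consecutive sites, so that $C_{\rm perc}(r)=P_{r+1}$. Let $Q_n(h)\le P_n(h)$ be the same probability for the landscape of a branch, along a path starting at its root. We set $Q_0=1$.

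Landscapes decrease with every $V_i$. Harris's inequality [15], which states that decreasing functions of independent variables are positively correlated, makes both sequences supermultiplicative. Define

$$\lambda(h)=\lim_nP_n^{1/n}=\sup_nP_n^{1/n}.$$

### A. Decoupling

For a path site $j$, let $U_j$ be the first $R_0$ generations of one of its side branches. The landscape is infinite at $V=0$. We can therefore fix $R_0$ and $v_0>0$ so that $V\le v_0$ on $U_j$ forces $u_j>2h_1$. In particular $Q_1>0$.

As long as $u_j\le2h_1$, some $k\in U_j$ has $V_k>v_0$, and $\partial u_j/\partial V_k=-G_{jk}u_k\le-c$. Multiplying the potentials in $U_j$ by $e^{-C\delta}$ thus raises $u_j$ by $\delta$, or beyond $2h_1$. It lowers no other component. Applying this map at every site and accounting for its Jacobian gives

$$\Pr(u_j\ge h-\delta_j\ \forall j\le n)\le e^{C\sum_j\min(\delta_j,h)}P_n(h). \tag{S7}$$

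The same bound holds on a branch, with $Q_n$ in place of $P_n$. In particular,

$$\lambda(h)\le\lambda(h-\delta)\le e^{C\delta}\lambda(h). \tag{S8}$$

Extend the path $1,\dots,N$ to an infinite line. The sources $b_i=1+\sum_{\rm side}y_k$ are independent and have all moments. They determine the landscape through $u_j=\sum_iG_{ji}b_i$, with $G_{ji}\le C\kappa^{-|i-j|}$.

Fix $n\in[1,N]$, and let $j$ maximize $b_i\kappa^{-|i-n|/2}$ over the line. Then $b_j\ge\kappa^{|j-n|/2}$, and both $u_j$ and $u_n$ are at most $Cb_j$. Deleting $j$ leaves two branches along the line, independent of each other and of $b_j$. If the path is open, their own landscapes are at least $h-Cb_j\kappa^{-|i-j|}$ at each path site $i$.

By Eq. (S7), these allowances cost a factor $(2b_j)^C$. Moving the cut from $j$ back to $n$ costs $C^{|j-n|}$, by $Q_{k+1}\ge Q_1Q_k$ and, if $j$ lies outside the path, by Eq. (S7) again. This is also a power of $2b_j$. Summing over $j$ gives

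$$\langle1+u_n;\ \text{path open}\rangle\le Q_{n-1}Q_{N-n}\sum_j\big\langle(2b)^C;\,b\ge\kappa^{|j-n|/2}\big\rangle\le CQ_{n-1}Q_{N-n}. \tag{S9}$$

Taking $n=1$ gives $P_N\le CQ_N$. General $n$ then gives $Q_{n+m}\le CQ_nQ_m$. Consequently

$$Q_n\asymp P_n\asymp\lambda^n . \tag{S10}$$

The case $n=1$ also shows that, conditionally on the event defining $Q_N$, the root landscape is below a constant $y_0$ with probability at least $1/2$.

### B. The threshold

For small $h$ we have $\lambda=1$. For large $h$, note that $u_j\ge h$ requires $b_i\ge c\,h\kappa^{|i-j|/2}$ for some $i$, with $c$ independent of $h$. Let $N_i$ count the sites $j\in[1,n]$ accounted for by $i$ in this way.

The $N_i$ are independent and at most logarithmic in $b_i/h$, and an open path needs $\sum_iN_i\ge n$. For large $h$, the moment bounds give $\langle(4K)^{N_i}\rangle\le2$ for $i\in[1,n]$, and a bounded product over all other $i$. Hence $\lambda\le1/(2K)$. By continuity, $K\lambda(h_c)=1$ for some $h_c$.

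If $K\lambda<1$, then $S$ is finite and there is no infinite cluster.

If $K\lambda(h)>1$, replace each $u_i$ by the smaller landscape of the ball of radius $R$ around $i$. Let $q_n$ be the resulting path probabilities. By Eq. (S8) and monotone convergence, $K^nq_n>1$ for some $n$ and $R$. Harris's inequality then makes $K^kq_k$ grow exponentially.

Two paths of $N$ sites that share their first $k$ sites are both open with probability at most $q_Nq_{N-k-2R}\le q_N^2/q_{k+2R}$, where $q_m=1$ for $m\le0$. The second moment of the number of open paths, divided by its squared mean, is therefore at most

$$C\sum_k\frac{K^{-k}}{q_{k+2R}}<\infty .$$

The second-moment method (cf. [16]) gives an infinite cluster with positive probability, hence almost surely by ergodicity.

### C. The exponents

It remains to show that $\lambda$ decreases at least linearly near $h_c$. Take $h_1=2h_c$, and a small $\eta>0$ with $\lambda(h_c-3\eta)\le3/4$. Since $P_1\le\lambda$, we have $\Pr(u<h_c-3\eta)\ge1/4$. Let $|h-h_c|\le\eta$ and $0<\delta\le\eta$.

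Remove a window of $2\ell+1$ consecutive sites from the interior of a path of $n$ sites. The rest of the path lies in two branches. By Sec. II A, the following has probability at least $cP_n(h+\delta)$: their own landscapes are at least $h+\delta$ along the path, and at most $y_0$ at their roots. Condition on two such branches.

The landscape of the middle component alone is below $h_c-3\eta$ at the center with probability at least $1/4$. The two branches add a term of conditional mean $O(\kappa^{-\ell})$ there. Fix $\ell$ so that $u<h_c-2\eta$ at the center with probability at least $1/8$.

Let $U$ be the union of the $U_j$ over the window. With probability at least $1/16$, in addition, all branches attached to the window or to $U$ have $y$ below a fixed constant. Condition further on the potentials outside $U$.

The minimum $F$ of $u$ over the window is now a decreasing function on $[0,W]^U$, with a bounded Lipschitz constant. It exceeds $2h_1$ at the origin and is below $h_c-2\eta$ at the opposite corner. Every segment parallel and close to the main diagonal therefore spends a length of at least $c\delta$ in $\{h\le F<h+\delta\}$. By Fubini's theorem, this set has probability at least $c\delta$.

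On this event the path is open at level $h$. Sites with $u<h+\delta$ exist on it, and all of them lie in the window. Disjoint windows thus give disjoint events. For large $n$ there are at least $cn$ such windows, so

$$P_n(h)-P_n(h+\delta)\ge cn\delta\,P_n(h+\delta).$$

Iterating in small steps and letting $n\to\infty$ gives $\lambda(h+\delta)\le e^{-c\delta}\lambda(h)$. With Eq. (S8), $h_c$ is unique and $-\ln(K\lambda)\asymp h-h_c$. Finally, set $E_{\rm perc}=1/h_c$. Equation (S10) gives $\xi=-1/\ln(K\lambda)$ and $S\asymp1/(1-K\lambda)$, which proves Theorem 2.

## III. Separation of the Two Transitions

Averaging $H_+u=1$ gives

$$\langle(V_0-\Delta)u_0\rangle=1 . \tag{S11}$$

By Eq. (3), the $u_0$-weighted mean of $V_0$ lies between $W/\ln(1+W/\mu_0)-\mu_0$ and $W/2$. Since $\langle u\rangle\to\infty$ as $W\downarrow W_{\min}$,

$$\frac{W_{\min}}{\ln(1+W_{\min}/\mu_0)}-\mu_0\le\Delta\le\frac{W_{\min}}2 . \tag{S12}$$

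From now on $W$ is slightly above $W_{\min}$. By Theorem 1, it suffices to compare $E_{\rm perc}$ with $E_*$.

### A. High connectivity

Let $K\ge100$, $x=W/K$ and $L=\ln(1+W/2\kappa)$. At $W_{\min}$, Eq. (11) gives $\ln(1+5x)\le x\le\ln(1+\kappa x)$. Hence $2.65<x<0.4\kappa$ and $L>\max(2.65,\tfrac12\ln K)$.

Equation (14) gives ${\rm Var}\,Y/\langle Y\rangle^2\le(K+1)/(\kappa W)<0.04$. By Eq. (3),

$$\langle u\rangle\ge\frac{L\langle Y\rangle}W,\qquad\langle u^2\rangle\le\frac{1.04\langle Y\rangle^2}{\mu_0W},\qquad\text{so}\qquad E_*\ge\frac{0.99\,\kappa L}{1.04\langle Y\rangle}.$$

At energy $E=2.5\kappa/\langle Y\rangle$, a site is open whenever $V_0\le X:=EY-2\kappa$. Here $\langle X\rangle=\kappa/2$ and $\langle X^2\rangle\le K/2$. Using $\min(X,W)\ge X-X^2/(4W)$,

$$\lambda\ge P_1\ge\frac{\kappa/2-1/(8x)}W>\frac1K .$$

Thus $E_{\rm perc}\le E$, and $E_{\rm perc}/E_*\le2.63/L$. This proves Theorem 3 for $K\ge100$.

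### B. The case $K=2$

Here $\Delta=3-2\sqrt2$ and $\mu_0=1/\sqrt2$. The left side of Eq. (S12) is increasing, and it exceeds $0.172>\Delta$ at $0.37$. So $2\Delta\le W<0.37$. Write $\sigma^2=W^2/12$.

*1. A variance inequality.* Let $\psi$ be the landscape of the lattice, or of a branch with a fixed positive boundary value, and let $G$ be the corresponding Green's function. As a function of one potential $V_j$,

$$\psi_i=A+\frac{G_{ij}}{G_{jj}}\psi_j,\qquad\psi_j=\frac{Y'}{\mu+V_j}.$$

Here $A\ge0$, $Y'>0$, $\mu\ge\mu_0$ and $G_{ij}/G_{jj}$ do not depend on $V_j$.

We have ${\rm Var}_V[(\mu+V)^{-1}]\le\sigma^2\langle(\mu+V)^{-2}\rangle_V^2$. This follows from $\sinh^{-2}t\ge t^{-2}-1/3$ at $t=\frac12\ln(1+W/\mu)$. Hence the mean conditional variance of $\psi_i$ due to $V_j$ is at most $\sigma^2\langle G_{ij}^2\psi_j^2\rangle$.

Let $\rho$ be the law on $[0,2\Delta]$ with density proportional to $(\mu_0+V)^{-2}$. Weight the disorder by $\psi_j^2$. The conditional density of any $V_l$ is then proportional to $[A+A'/(\mu+V_l)]^2$ with $A,A'\ge0$. Its ratio to $(\mu_0+V_l)^{-2}$ is increasing, so it stochastically dominates $\rho$. By sequential coupling, the weighted measure dominates the product of copies of $\rho$.

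Since $G_{ij}^2$ is decreasing, the Efron–Stein inequality [15] gives, for any set of sites $J$,

$${\rm Var}\,\langle\psi_i\mid V_J\rangle\le\sigma^2\sum_{j\in J}\langle G_{ij}^2\rangle_\rho\,\langle\psi_j^2\rangle . \tag{S13}$$

*2. Green's functions under $\rho$.* Direct integration shows that $\rho$ has mean above $0.149$ and variance below $0.0097$.

The cavity function $g$ is a $\frac12$-Lipschitz function of $V-g_1-g_2$. Under any product law, induction on the depth therefore gives ${\rm Var}\,g\le\frac12{\rm Var}\,V$.

If a random variable $X\ge d>0$ has mean at least $m$ and variance at most $v$, expansion about its mean gives

$$\langle X^{-1}\rangle\le\frac1m+\frac v{m^2d},\qquad\langle X^{-2}\rangle\le(m-\delta)^{-2},\qquad\delta=\frac{v(m+2d)}{2d^2}<m .$$

The first bound, with $(m,d,v)=(1.9374,\sqrt2,0.0194)$, proves $\langle g\rangle_\rho\le0.52$ by induction on the depth. We apply the second bound three times. In the table, $t\le1/\sqrt2$ is a fixed cavity value, and $\delta$ is largest at $t=1/\sqrt2$.

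| $X$ | $m$ | $d$ | $v$ | bound on $\delta$ |
|---|---|---|---|---|
| $1.9-g$ | $1.38$ | $1.19$ | $0.0049$ | $0.007$ |
| $a-1/1.9-t$ | $1.931-t$ | $1.595-t$ | $0.0146$ | $0.028$ |
| $1/G_{00}$, given $g_1=t$ | $1.937-t$ | $1.414-t$ | $0.0194$ | $0.052$ |

Put $\chi(t)=(1.9-t)^{-2}$. The three rows give, respectively:

- $\langle\chi(g)\rangle_\rho\le0.531$.
- $\langle g^2\chi(g)\rangle_\rho\le\chi(t)/3.61$ for $g=1/(a-t)$.
- $\langle G_{00}^2\mid g_1=t\rangle_\rho\le1.026\,\chi(t)$.

Iterating the second along a path gives $\langle g_1^2\cdots g_n^2\chi(g_1)\rangle_\rho\le3.61^{-n}\langle\chi(g)\rangle_\rho$. Harris's inequality removes the factor $\chi$. For $j$ at distance $n$ from $0$, we obtain

$$\langle g_1^2\cdots g_n^2\rangle_\rho\le3.61^{-n},\qquad\langle G_{0j}^2\rangle_\rho\le0.55\cdot3.61^{-n}. \tag{S14}$$

Since $\sum_{n\ge1}2^{n-1}3.61^{-n}=1/1.61$, the second quantity sums to at most $0.342$ over one branch, and to at most $1.58$ over the lattice.

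*3. The landscape at level $h=1/E_*$.* Let $\phi=u/h-1$. The definition of $E_*$ gives

$$\varepsilon:=\langle\phi^2\rangle=-\langle\phi\rangle,\qquad\langle(u/h)^2\rangle=\langle u/h\rangle=1-\varepsilon .$$

So ${\rm Var}\,\phi=\varepsilon(1-\varepsilon)$, and Eq. (S13) gives $\varepsilon\le1.58\sigma^2<0.0181$.

Equation (S11), the Cauchy–Schwarz inequality and Eq. (S13) with $J=\{0\}$ give

$$W/2-\Delta\le\sigma^2\sqrt{0.55/(1-\varepsilon)}+o(1).$$

Hence $W<0.361$ and $\sqrt\varepsilon<0.131$. Equation (2) now implies $g\ge3/7$ and, by Jensen's inequality, $\langle g\rangle\ge0.49$.

For the branch rooted at a neighbor $k$ of $0$, define

$$w_k=y_k/h+g_k-1=\phi_k-g_k\phi_0 .$$

Bounding the covariance by Eq. (S13), with $J$ equal to that branch, gives

$$\langle w\rangle=-(1-\langle g\rangle)\varepsilon-{\rm Cov}(g_k,\phi_0)\ge-\big(0.51\cdot1.58+\sqrt{0.342/2}\big)\sigma^2\ge-1.22\,\sigma^2 .$$

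Moreover, $1+w_k$ is the root value of the branch solution with sources $1/h$ and boundary value $1$. This solution is $\psi_j=u_j/h-G^{\rm branch}_{jk}\phi_0$, so $\|\psi_j\|_2\le1+0.131/\sqrt2$. Equations (S13) and (S14) give ${\rm Var}\,w\le0.742\,\sigma^2$.

Therefore $X=(\Delta+w)/W$ satisfies

$$\langle X\rangle>0.4385,\qquad{\rm Var}\,X<0.0619 .$$

Replacing $h$ by $h'=(1+\eta)h$ in the definition of $w$ changes it by at most $\eta$ in $L^2$. We fix $\eta>0$, independent of $W$, so that at level $h'$ we still have $\langle X\rangle>0.438$ and ${\rm Var}\,X<0.062$.

*4. Open paths at level $h'$.* Along a ray, Eq. (2) becomes

$$w_j=g_j(\omega_j+w_{j+1}),\qquad\omega_j=1/h'+\Delta-V_j+w_j^{\rm side}.$$

The $\omega_j$ are independent, and $\omega_j$ is independent of $w_{j+1}$. Averaging over $V_j$ and using the Cauchy–Schwarz inequality gives, with $m=0.438-x$,

$$\Pr(\omega\ge xW)\ge\langle\min(X-x,1)\rangle\ge\tfrac12\Big[1+m-\sqrt{(1-m)^2+0.062}\Big].$$

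The right side is concave in $x$. It is positive at $x=0.42$ and exceeds $0.7$ at $x=-0.315$. So $\omega/(0.42W)$ stochastically dominates a variable $\hat\omega$ that has density $2/5$ on $[-3/4,1]$ and equals $-\infty$ otherwise.

Consider the chain $v\mapsto\frac37(v+\hat\omega)$, killed when it becomes negative. It stays in $[0,3/4]$ while it survives. Since $g\ge3/7$, it bounds $w/(0.42W)$ from below when started from $v=0$ at a site with $w\ge0$. Its transition operator acts on $\varphi(v)=1+6v/5$ as

$$\frac25\int_0^{1+v}\varphi(3s/7)\,ds=\frac25\Big[(1+v)+\frac9{35}(1+v)^2\Big]\ge\frac{88}{175}\,\varphi(v).$$

Hence $\Pr(w_1,\dots,w_n\ge0)\ge c\,(88/175)^n$.

Finally, $u_j/h'-1=w_j+g_j(u_{j-1}/h'-1)$. If $u_0\ge h'$ and all these $w_j$ are nonnegative, the whole path is open. Harris's inequality therefore gives

$$\lambda(h')\ge\frac{88}{175}>\frac12 .$$

It follows that $E_{\rm perc}\le E_*/(1+\eta)$ for all $W$ sufficiently close to $W_{\min}$. This completes the proof of Theorem 3.
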